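# Survey propagation is exact for almost every constraint of large arity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Survey Propagation (SP) can be written down for any constraint satisfaction problem on a finite domain, but its general derivation is heuristic. We prove that it is exact for almost every predicate of large arity, over any fixed domain. Just below the SAT/UNSAT transition, the SP iteration computes the true histograms of warnings over clusters of solutions, and the SP complexity counts these clusters. The satisfiability threshold exists and equals the first zero of the complexity. No convexity or symmetry of the predicate is assumed.

## I. Introduction

In this paper we derive the SP equations rigorously for a generic constraint satisfaction problem (CSP). Braunstein, Mézard, Weigt and Zecchina [1] extended SP [2] to arbitrary discrete CSPs by giving the variables "joker" states. They assumed that the warnings entering a variable are independent when a cluster of solutions is picked at random. They left open the problem of defining the clusters and deducing the equations from that definition. We solve this problem near the threshold, for all but a vanishing fraction of the predicates of large arity. We also prove that the resulting prediction for the threshold [2,3] is exact.

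Earlier rigorous work goes in three directions. First, SP for satisfiability can be rewritten as Belief Propagation on partial assignments [4,5]. This identity does not relate it to the actual clusters.

Second, exact thresholds are known for particular constraints. For $k$-SAT, Ding, Sly and Sun proved the SP value for large $k$ [6]. Carenini proved that a threshold exists for all $k$ [7], Panchenko characterized it by the Mézard–Parisi formula [8], and Achlioptas and Vorobyev proved the SP value for every $k\ge3$ [9]. The upper bounds in [6,8,9] rest on interpolation [10], which needs a convexity property of the clause. Clusters are also well understood in regular NAE-SAT [11], and thresholds are known for linear and certain uniquely extendable constraints [12].

Third, for general predicates there are bounds on the threshold [13,14] and, under symmetry and positivity hypotheses, a formula for the condensation point [15]. CSPs with random truth tables were studied non-rigorously with SP in [16]. To our knowledge, neither the exact threshold nor the validity of SP had been proved for them.

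We work directly with the uniform measure on clusters. There are two new ingredients. One is a stability estimate, which shows that a single hard constraint rarely destroys most clusters. The other is a contraction argument, which controls at once the correlations between clusters and the correlations inside a cluster. The remaining tools are borrowed: first-moment separation of clusters [17], balanced weights [18], pinning [19,20], and the Aizenman–Sims–Starr scheme [21]. The stability estimate compares constraints with fixed variables. Comparisons of this kind, in the opposite direction, appear in [7,8].

The paper is organized as follows. Sec. II defines the ensemble and the clusters. Sec. III gives the SP equations and the theorem. Sec. IV describes the solution space, and Sec. V proves the stability estimate. Sec. VI constructs the SP fixed point, and Sec. VII identifies it with the true histograms. Sec. VIII computes the complexity and the threshold.

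## II. Generalities

### A. Constraint satisfaction problems

The variables $x_1,\dots,x_n$ take values in $\Omega=\mathbb Z_q$. Fix a predicate $P:\Omega^k\to\{0,1\}$. A *constraint* consists of distinct indices $i_1,\dots,i_k$ and shifts $c_1,\dots,c_k\in\Omega$. It is satisfied when
$$P(x_{i_1}+c_1,\dots,x_{i_k}+c_k)=1 .$$
For $q=2$ the shifts are the usual negations. The instance $G(n,\alpha)$ has a Poisson$(\alpha n)$ number of independent, uniformly random constraints.

We use two standard facts [22] about a Poisson process $G$ of intensity $\Lambda$. They are the Mecke formula and the Poincaré inequality:
$$\mathbb E\sum_{a\in G}f(a,G-a)=\int\mathbb Ef(a,G)\,\Lambda(da),\qquad \operatorname{Var}f(G)\le\int\mathbb E\,[f(G+a)-f(G)]^2\,\Lambda(da).$$

Fix $q\ge2$ and $0<p_0<1/2$, and put
$$\varepsilon=2^{-k/4},\qquad \eta=e^{-\sqrt k},\qquad b=\lceil k^{1/3}\rceil .$$
The letters $c,C$ denote positive constants depending only on $q,p_0$. The letter $A$ denotes a quantity bounded by $\exp(Ck^{1/3})$. All three may change from line to line. The arity $k$ is large and fixed. Thus $A$ absorbs powers of $k$, we have $A\eta^{1/3}\le\eta^{1/4}$, and $e^{-ck}$ is smaller than any fixed power of $\eta$. The symbols $O,o,\Omega(\cdot)$ refer to $n\to\infty$, and $\|\cdot\|$ is the $\ell^1$ norm.

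### B. Generic predicates

**Definition 1.** A predicate of density $p=\mathbb E_xP(x)\in[p_0,1-p_0]$ is **generic** if the following hold.

- **(P1)** $|\mathbb E_xP(x)P(x+y)-p^2|\le\varepsilon$ for every $y\ne0$.
- **(P2)** Choose any two coordinates and fix the others uniformly at random. The remaining $q\times q$ table is within total variation distance $\varepsilon$ of a table of independent Bernoulli$(p)$ entries.
- **(P3)** For any $b$ coordinates and any values of the others, some values on these $b$ coordinates satisfy $P$.

**Lemma 1.** *If the entries of $P$ are independent Bernoulli$(\bar p)$, with $p_0<\bar p<1-p_0$, then $P$ is generic with probability tending to $1$ as $k\to\infty$.*

*Proof.* The density and the correlations in (P1) have means $\bar p$ and $\bar p^2$. One entry changes them by at most $2q^{-k}$. Each table frequency in (P2) is an average of $q^{k-2}$ independent indicators. By bounded differences, each of these quantities deviates by $c\varepsilon$ with probability at most $2\exp(-c'\varepsilon^2q^k)$, and a union bound applies. Property (P3) fails with probability at most $2^kq^k(1-\bar p)^{q^b}$. ∎

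The choice $\bar p=1/2$ shows that almost all predicates are generic. From now on $P$ is generic.

### C. Clusters and cavities

**Definition 2.** Two solutions are adjacent if their Hamming distance is at most $n/4$. A **cluster** is a connected component of the set of solutions. The **field** of variable $i$ in a cluster $\mathcal C$ is $B_i(\mathcal C)=\{x_i:x\in\mathcal C\}$. The variable is **frozen** if $|B_i|=1$, and is a **joker** otherwise.

**Definition 3.** The **cavity instance** $G^{(i)}$ is obtained by deleting the constraints that contain $i$. Let $a$ be such a constraint and $\mathcal C$ a cluster of $G^{(i)}$. The **warning** from $a$ to $i$ is the set of values of $x_i$ that satisfy $a$ together with some element of $\mathcal C$.

Our sets list allowed values, so they are the complements of those in [1]. Let $\widehat H_i$ be the histogram of the field of $i$ over the clusters of $G$. Let $\widehat Q_{a\to i}$ be the histogram of the warning over the clusters of $G^{(i)}$. Every cluster has the same weight. If there are no solutions, these histograms are defined arbitrarily.

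## III. Survey propagation

### A. The equations

Messages $H$ are probability distributions on the nonempty subsets of $\Omega$. We write $H_*$ for the uniform distribution on singletons.

A constraint $a$ containing $i$ receives messages $H_{j\to a}$ from its other variables. Draw independent sets $B_j\sim H_{j\to a}$ and put
$$U_a=\{x_i\in\Omega:\ a\text{ is satisfied by }x_i\text{ and some }(x_j)\in\textstyle\prod_jB_j\}.\tag{1}$$
The survey $Q_{a\to i}$ is the law of $U_a$. For independent $U_a\sim Q_{a\to i}$, define
$$W(B)=\mathbb P\Big(\bigcap_{a\ni i}U_a=B\Big)\quad(B\neq\emptyset),\qquad z=\sum_BW(B),\qquad H_i=W/z .\tag{2}$$
The message $H_{i\to a}$ is defined in the same way with $a$ omitted. These are the SP equations of [1].

We iterate them in parallel, starting from $H^0_{j\to a}=H^0_j=H_*$. The messages $H^R_{j\to a}$ determine $Q^R_{a\to i}$, and these determine $H^{R+1}_{i\to a}$ and $H^{R+1}_i$. By (P3), $z$ is always positive.

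### B. The complexity

A *branch* is a constraint with random shifts, a uniformly random output position, and $k-1$ input messages. A *star* is a variable with $d\sim\text{Poisson}(k\alpha)$ independent branches. If the inputs are independent with law $\pi$, let $\mathcal T\pi$ be the law of the output (2). Put $\pi_R=\mathcal T^R\delta_{H_*}$.

Given $\pi$, let $z_{\rm v}$ be the normalization $z$ of a star. Let $z_{\rm c}$ be the probability that $\prod_{j=1}^kB_j$ contains a tuple satisfying a given random constraint, where $B_j\sim H_j$ and the $H_j\sim\pi$ are independent. The complexity [2,3] is
$$\Sigma(\alpha)=\mathbb E\log z_{\rm v}-(k-1)\alpha\,\mathbb E\log z_{\rm c},\qquad\text{evaluated at }\pi=\lim_R\pi_R.\tag{3}$$

### C. The result

Put $s(\alpha)=\log q+\alpha\log p$. Define $I=[\alpha_0,\alpha_1]$ by $s(\alpha_0)=\eta^3$ and $s(\alpha_1)=0$. Thus $\alpha_1$ is the first-moment bound.

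**Theorem.** *There is $k_0(q,p_0)$ such that the following hold for every generic predicate of arity $k\ge k_0$.*

*(a) For $\alpha\in I$, the laws $\pi_R$ converge to a fixed point of $\mathcal T$. The function $\Sigma$ is continuous on $I$. It has a smallest zero $\alpha_{\rm SP}$ in $I$, and $\alpha_0<\alpha_{\rm SP}<\alpha_1$.*

*(b) With high probability, $G(n,\alpha)$ is satisfiable if $\alpha<\alpha_{\rm SP}$ and unsatisfiable if $\alpha>\alpha_{\rm SP}$.*

*(c) For $\alpha_0\le\alpha<\alpha_{\rm SP}$, the number $N$ of clusters satisfies $n^{-1}\log N\to\Sigma(\alpha)>0$ in probability.*

*(d) For the same $\alpha$, the iteration computes the true histograms:*
$$\lim_{R\to\infty}\limsup_{n\to\infty}\ \frac1n\,\mathbb E\sum_i\Big(\|\widehat H_i-H_i^R\|+\sum_{a\ni i}\|\widehat Q_{a\to i}-Q^R_{a\to i}\|\Big)=0 .$$

By monotonicity, (b) also holds with exactly $\lfloor\alpha n\rfloor$ constraints.

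## IV. Clustering

In this section $\alpha$ lies in $I$, or tends to a point of $I$. We condition on the number $M$ of constraints and write $s=s(M/n)$. With probability $1-e^{-\Omega(n)}$ we have $s\le2\eta^3$ and $\alpha_1/2\le M/n\le2\alpha_1$. In upper bounds on moments we may treat the indices of a constraint as independent. This costs a factor $(1+O(1/n))^M=O(1)$.

By (P1), two configurations at distance $un$ both satisfy a random constraint with probability at most
$$p^2+p(1-p)(1-u)^k+\varepsilon .\tag{4}$$
Put $\varepsilon'=k^2\sqrt\varepsilon$ and
$$\psi(u)=u\log(eq/u)+\frac Mn\log\big(p+(1-p)e^{-ku}+\varepsilon'\big).$$
Then $\psi(u)\le u\log(eq/u)-c\min(ku,1)+C\varepsilon'$. It follows that
$$\psi\le e^{-ck}\ \text{ on }[0,k^{-1/2}],\qquad \psi\le-\eta\ \text{ on }[\eta,k^{-1/2}].\tag{5}$$

### A. Separation and jokers

Join two jokers of a cluster if they share a constraint. A *component* will mean a connected component of this graph.

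**Lemma 2.** *With probability $1-e^{-\Omega(n)}$:*

*(i) solutions in the same cluster are at distance less than $\eta n$, and solutions in different clusters agree on less than a fraction $1/q+\eta$ of the variables;*

*(ii) every cluster has at most $2\eta n$ jokers;*

*(iii) every cluster is the Cartesian product of its frozen values and its projections on the components.*

*Proof.* Consider pairs of solutions that agree on a fraction $r\in[1/q+\eta,\,1-k^{-1/2}]$. By (4) and Hoeffding's inequality, their expected number has exponential rate at most
$$2s-2(r-1/q)^2+C(r^k+\varepsilon).$$
This is negative. For $r\le3/4$, the term $-2\eta^2$ dominates the positive terms. For $r>3/4$, use $r^k\le\eta$. Pairs at distance $un$ with $u\in[\eta,k^{-1/2}]$ have rate at most $s+\psi(u)<0$. So none of these pairs exists, and (i) follows.

Suppose a cluster has more than $2\eta n$ jokers, and fix $x$ in it. Take other elements of the cluster, one at a time, until the set $J$ on which some of them differ from $x$ has size $un$ with $\eta<u\le2\eta$. For each $i\in J$, take a value $y_i\ne x_i$ from one of these elements. Put $y=x$ outside $J$.

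Every constraint with exactly one variable in $J$ is then satisfied by both $x$ and $y$. For a given pair $(x,y)$, a random constraint is consistent with these requirements with probability at most
$$p-ku(1-u)^{k-1}(p-p^2-\varepsilon)\le p(1-cku).$$
The expected number of such pairs has rate at most $s+u\log(eq/u)-cku<0$. This proves (ii).

By (ii), every solution that takes the frozen values of a cluster belongs to that cluster. Each constraint meets at most one component, which gives (iii). ∎

### B. A starting density

**Lemma 3.** *With probability bounded away from zero, $G(n,\alpha_0)$ has at least $e^{\eta^3n/9}$ clusters.*

*Proof.* We may assume $s\ge\eta^3/2$. By (P1), every nonconstant Fourier coefficient of $P$ has modulus at most $\sqrt{2\varepsilon}$.

We seek a weight $w=P(1+g)$ whose Fourier coefficients of degree one vanish, where $g$ is a sum of centered functions of single coordinates. This is a linear system of dimension $k(q-1)$. Its matrix is $p\,\mathrm{Id}+O(\sqrt\varepsilon)$ entrywise, and its right side has entries $O(\sqrt\varepsilon)$. Hence it has a solution with $\max|g|\le Ck\sqrt\varepsilon$.

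Let $Z$ be the sum, over all configurations, of the product of the weights $w$ of the constraints. Only solutions contribute, and
$$\frac{\mathbb EZ^2}{(\mathbb EZ)^2}\le O(1)\,\mathbb E\,\Phi(\omega)^M,\qquad \Phi(\omega)=\sum_{S\in\Omega^k}\frac{|\hat w(S)|^2}{\hat w(0)^2}\prod_j\hat\omega(S_j).$$
Here $\omega$ is the empirical distribution of the difference of two uniform configurations. By (4),
$$\Phi(\omega)\le p^{-1}\big(p+(1-p)\omega(0)^k+\varepsilon'\big).\tag{6}$$
Let $\beta$ be the $\ell^1$ distance from $\omega$ to the uniform distribution. Then $\mathbb P(\beta\ge t)\le2^qe^{-nt^2/2}$. There are three ranges.

- *$\beta<1/2$.* Apply (6) to the equal mixture of $\delta_0$ and the uniform distribution. This gives $\sum_{S\ne0}|\hat w(S)|^22^{-|S|}\le e^{-ck}$, where $|S|$ is the degree. The terms of degree one vanish, and $\beta^{|S|}\le4\beta^22^{-|S|}$ for $|S|\ge2$. So $\Phi\le1+e^{-ck}\beta^2$, and this range contributes $O(1)$.
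- *$\beta\ge1/2$ and $\omega(0)\le1-k^{-1/2}$.* The contribution is at most $2^qe^{-n/8}(1+C\eta)^M$.
- *$u=1-\omega(0)<k^{-1/2}$.* Each value of $u$ contributes at most $e^{n(\psi(u)-s)}\le e^{-\eta^3n/3}$.

By the Paley–Zygmund inequality, $Z\ge\mathbb EZ/2$ with probability bounded away from zero. Pairs at distance at most $n/4$ have $\beta\ge1/2$. Their total weight $Z_{\rm close}$ is therefore at most $e^{-\eta^3n/8}(\mathbb EZ)^2$ with high probability. By Lemma 2 and Cauchy–Schwarz, there are at least $Z^2/Z_{\rm close}$ clusters. ∎

## V. Stability of the number of clusters

For $S\subset\Omega^n$, let $N(S)$ be the largest size of a subset of $S$ whose pairwise distances exceed $n/4$. Put
$$L(S)=\log\max\{N(S),2^k\}.$$
This function is increasing in $S$, and
$$L(S_1\cup\dots\cup S_r)\le\max_lL(S_l)+\log r.\tag{7}$$
We write $N(G)$ and $L(G)$ when $S$ is the set of solutions of $G$. On the event of Lemma 2, $N(G)$ is the number of clusters.

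### A. A constraint is weaker than a pattern

A *pattern* is an assignment of values to some variables. We identify a pattern or a constraint with the set of configurations satisfying it.

**Lemma 4.** *Let $S\subset\Omega^n$ be constant on a set $V$ of at most $n/2$ variables. Form a constraint $a$ as follows. Put prescribed variables of $V$ in at most $k/2$ positions, put distinct random variables from outside $V$ in the other positions, and choose random shifts. Let $\sigma$ be a uniformly random pattern on these random variables. Set*
$$X=L(S)-L(S\cap a),\qquad Y=L(S)-L(S\cap\sigma).$$
*Then $\mathbb EX^2\le Ck^2+e^{-ck}\,\mathbb EY^2$ for large $n$.*

*Proof.* We may assume $N(S)>2^k$, since otherwise $X=0$. Fix $x\ge x_0:=k\log q+1$ and put $K=e^{k/50}$. Given the variables of $a$, call a pattern $\sigma$ on them *heavy* if $L(S\cap\sigma)\ge L(S)-x$. If $X>x$, no heavy pattern satisfies $a$.

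*Case 1: there are at least $K$ heavy patterns.* Apply Chebyshev's inequality to the number of heavy patterns that satisfy $a$. By (P1), the probability over the shifts that this number is zero is at most $(1/K+\varepsilon)/p^2$. Moreover, if $X>x$ for even one choice of shifts, then by (P3) at least a fraction $q^{-b}$ of all patterns are not heavy. So this case contributes at most $e^{-ck}\,\mathbb P(Y>x)$ to $\mathbb P(X>x)$.

*Case 2: there are fewer than $K$ heavy patterns.* Fix a set $\mathcal Y\subset S$ attaining $N(S)$. The non-heavy patterns together contain at most $q^ke^{-x}|\mathcal Y|<|\mathcal Y|/2$ of its points. Split the random variables into two groups, each of size at least $k/5$. Both of the following events occur.

- $E'$: two independent uniform points of $\mathcal Y$ agree on the first group with probability at least $1/(4K)$.
- $E''$: at least half of the patterns $\sigma_2$ on the second group satisfy $L(S)-L(S\cap\sigma_2)>x-x_0$.

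For $E'$, note that half of $\mathcal Y$ lies in fewer than $K$ patterns. For $E''$, apply (7) to every $\sigma_2$ that is not the restriction of a heavy pattern.

Distinct points of $\mathcal Y$ differ on more than $n/4$ variables. Conditionally on the second group, Markov's inequality therefore gives
$$\mathbb P(E')\le4K(0.76^{k/5}+2^{-k})\le e^{-ck}.$$
The event $E''$ depends only on the second group, and $\mathbb P(E'')\le2\,\mathbb P(Y>x-x_0)$.

The two cases give $\mathbb P(X>x)\le e^{-ck}\,\mathbb P(Y>x-x_0)$ for all $x\ge x_0$. Integrate against $2x\,dx$. ∎

### B. Bounded increments

**Lemma 5.** *Let $G=G(n,\alpha)$ with $\alpha\le2\alpha_1$, and let $a$ be an independent random constraint. For large $n$,*
$$\mathbb E[L(G)-L(G+a)]^2\le A,\qquad \mathbb E[L(G^{(i)})-L(G)]^2\le A .$$
*Consequently $\operatorname{Var}L(G)\le An$, and $\alpha\mapsto\mathbb EL(G)/n$ is Lipschitz, uniformly in $n$.*

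*Proof.* Consider Poisson instances whose intensity is at most that of $G(n,2\alpha_1)$, with at most $t$ variables fixed to prescribed values. Add a uniformly random constraint, either unconditioned or conditioned to contain one prescribed fixed variable. Let $\Gamma_t$ be the supremum, over all these choices, of the mean square decrease of $L$.

We first bound the decrease $Y_1$ caused by fixing one more variable $i$. Delete the constraints containing $i$, which can only increase $L$. Fixing the now isolated variable lowers $L$ by at most $\log q$, by (7). Then restore the deleted constraints at independent uniform times in $[0,1]$.

Suppose the $l$-th of them lowers $L$ by $X_l$ and is followed by $f_l$ others. Cauchy–Schwarz gives
$$\Big(\sum_lX_l\Big)^2\le2\sum_l(1+f_l)^2X_l^2 .$$
The instance present at any given time belongs to the class defining $\Gamma_{t+1}$, and it is independent of later arrivals. The constraints containing $i$ have total intensity at most $2k\alpha_1$. The Mecke formula thus yields
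$$\mathbb EY_1^2\le\mathbb E\Big(\log q+\sum_lX_l\Big)^2\le C+Ck^3\,\Gamma_{t+1}.\tag{8}$$

Now let $t\le1+k\lceil\log n\rceil$. The added constraint contains more than $k/2$ fixed variables with probability less than $n^{-3}$, and $L$ never decreases by more than $n\log q$. In all other cases Lemma 4 applies. Its variable $Y$ is a sum of at most $k$ decreases of the kind bounded in (8). Therefore
$$\Gamma_t\le Ck^2+e^{-ck}k^2\big(C+Ck^3\Gamma_{t+k}\big)\le Ck^2+\tfrac1{10}\Gamma_{t+k}.$$
Iterate this $\lceil\log n\rceil$ times and use $\Gamma_t\le(n\log q)^2$. We get $\Gamma_1\le Ck^2$, which proves the first bound.

The second bound follows from (8) with $t=0$, since $0\le L(G^{(i)})-L(G)\le\log q+\sum_lX_l$. The variance bound is the Poincaré inequality. Finally, the derivative of $\mathbb EL(G)/n$ in $\alpha$ is $\mathbb E[L(G+a)-L(G)]$. ∎

## VI. The fixed point

In this section $\alpha\in[\alpha_1/2,2\alpha_1]$. Put $\nu(H)=\min_x\mathbb P_{B\sim H}(x\in B)$.

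**Definition 4.** A law on messages is **regular** if $\mathbb E\|H-H_*\|\le\eta$ and $\mathbb E(q\nu(H))^{-4}\le2$.

### A. Estimates for one branch

Consider a branch whose inputs $H_j$ are independent with a regular law. Write
$$Q(T)=\mathbb P(U\supset T),\qquad Q(x)=Q(\{x\}),\qquad Q_-=\min_xQ(x).$$
Let $\theta=\varepsilon+\sum_j\|H_j-H_*\|$, and let $\theta_j$ be the same expression without the term $j$. Property (P2) gives
$$|Q(x)-p|\le\theta,\qquad Q(T)\le p^2+\theta\quad(|T|\ge2),\qquad \big|Q(x\mid B_j=B)-1+(1-p)^{|B|}\big|\le\theta_j.\tag{9}$$

Choose any block of $b$ inputs and reveal the sets $B_j$ outside it. By (P3), some values on the block complete a satisfying tuple. Hence $Q_-\ge\prod_{j\in\text{block}}\nu(H_j)$. Use two disjoint blocks that avoid any two given inputs. Then $Q_-^{-8}$ is at most the product of $\nu(H_j)^{-4}$ over both blocks. This gives the first bound below, and Cauchy–Schwarz gives the other two:
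$$\mathbb E[Q_-^{-8}\mid\text{any two inputs}]\le A,\qquad \mathbb E[\theta Q_-^{-4}]\le A\sqrt\eta,\qquad \mathbb E[\theta_jQ_-^{-4}\mid\text{input }j]\le A\sqrt\eta.\tag{10}$$

### B. Contraction

**Lemma 6.** *Give the inputs of a star independent copies of a pair $(H,H')$. Assume that $H$ has a regular law and that $\Delta=\mathbb E\|H-H'\|\le\eta^{1/3}$. Let $(W,z)$ and $(W',z')$ be the two outputs in (2). Put $c_0=p/(8q)$ and $\rho=\eta^{1/4}$. Then*
$$\mathbb E\,\frac{\|W'-z'W/z\|}{z}+\mathbb P(z'<c_0z)\le\rho\Delta .$$

No regularity is required of $H'$. This is what will let us apply the lemma to actual clusters.

*Proof.* For one branch, put
$$e_j=\|H_j-H_j'\|,\qquad r(x)=\frac{Q'(x)}{Q(x)},\qquad D=\max_{T\ne\emptyset}\frac{|Q'(T)-Q(T)|}{Q_-}.$$
Since $D\le\sum_je_j/Q_-$, (10) gives $\mathbb ED\le A\Delta$.

*Step 1: the ratios $r(x)$ are nearly equal.* The function $Q(x)$ is multilinear in the inputs. So
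$$Q'(x)=Q(x)+\sum_j\delta_j(x)+\text{remainder},\qquad \delta_j(x)=\sum_B(H'_j-H_j)(B)\,Q(x\mid B_j=B),$$
with a remainder of modulus at most $\sum_{i\ne j}e_ie_j$. We have $|\delta_j(x)|\le e_j$. By (9), $|\delta_j(x)-\delta_j(0)|\le2\theta_je_j$ and $|Q(x)-Q(0)|\le2\theta_j$. Thus
$$|r(x)-r(0)|\le4\sum_j\frac{e_j\theta_j}{Q_-^2}+2\sum_{i\ne j}\frac{e_ie_j}{Q_-}.$$
By (10), the expectation is at most $A\eta^{1/3}\Delta$.

*Step 2: the first term.* For every $\lambda\ge0$ we have $\|W'-z'W/z\|\le2\|W'-\lambda W\|$. Take $\lambda=\prod_ar_a(0)$. Note that $\sum_{B\supset T}W(B)=\prod_aQ_a(T)$, and that $z\ge\prod_aQ_a(x)$ for every $x$. By Möbius inversion, it suffices to bound $\mathbb E|\prod_af_a-\prod_ag_a|$ for each nonempty $T$, where $x\in T$ is fixed and
$$f=Q'(T)/Q(x),\qquad g=r(0)\,Q(T)/Q(x).$$
Telescoping and the Mecke formula give
$$\mathbb E\Big|\prod_af_a-\prod_ag_a\Big|\le k\alpha\,\mathbb E|f-g|\,\exp\big(k\alpha(\mathbb E\max(f,g)-1)\big).$$
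Here $|f-g|\le2D$ and $\max(f,g)\le Q(T)/Q(x)+D$.

If $T=\{x\}$, the exponential is at most $2$ and Step 1 applies. If $|T|\ge2$, then (9) and (10) give $\mathbb E[Q(T)/Q(x)]\le p+A\sqrt\eta$, so the exponential is at most $e^{-ck}$. In both cases the bound is $A\eta^{1/3}\Delta$.

*Step 3: the second term.* We use an elementary fact. If $y_1$ is the largest of the nonnegative numbers $y_i$, then
$$\sum_{i\ne j}y_iy_j\ge\Big(\sum_{i\ne1}y_i\Big)^2.\tag{11}$$
Put $r_-=\min_xr(x)$. Suppose that $r_-<p/4$, and let $e_j$ be the largest of the $e_i$. Then $ke_j\ge Q_-/2$. By (9), $Q'(x)\ge p-\theta_j-\sum_{i\ne j}e_i$ for every $x$. So either $\theta_j\ge p/4$ or $\sum_{i\ne j}e_i\ge p/4$.

By (10), the first alternative has probability at most $C\sum_jk\,\mathbb E[e_j\theta_j/Q_-]\le A\sqrt\eta\,\Delta$. By (11), the second has probability at most $A\Delta^2$.

In the star, put $y_a=(1-r_{a,-})_+\le D_a$. By (11), the sum of all the $y_a$ but the largest exceeds $1/2$ with probability at most $4(k\alpha\,\mathbb ED)^2$. So, except with probability $A\eta^{1/3}\Delta$, we have $\prod_ar_{a,-}\ge p/8$. In that case
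$$z'\ge\max_x\prod_aQ'_a(x)\ge\frac p8\max_x\prod_aQ_a(x)\ge c_0z .\qquad∎$$

### C. Convergence

**Lemma 7.** *The map $\mathcal T$ preserves regularity, and $\pi_R$ converges to its unique regular fixed point. The function $\Sigma$ is finite and continuous.*

*Proof.* For two regular laws, Lemma 6 bounds the mean distance of the outputs by $(2+1/c_0)\rho\Delta\le\Delta/2$. So $\mathcal T$ halves their Wasserstein distance.

When all inputs equal $H_*$, compare $W$ with $qp^dH_*$ by Möbius inversion. This gives
$$\|W/z-H_*\|\le C\Big[\Big(\frac{p+\varepsilon}{p-\varepsilon}\Big)^d-1+\Big(\frac{p^2+\varepsilon}{p-\varepsilon}\Big)^d\Big],$$
whose mean is at most $e^{-ck}\le\eta/2$. Together with the contraction, this preserves the first regularity condition.

For the second condition, put $Q_+=\max_xQ(x)$. Then $q\nu(W/z)\ge\prod_aQ_{a,-}/Q_{a,+}$. By (9) and (10), $\mathbb E(Q_+/Q_-)^4\le1+A\sqrt\eta$. Hence $\mathbb E(q\nu)^{-4}\le\exp(k\alpha A\sqrt\eta)\le2$.

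The regular laws form a closed set, so Banach's theorem gives the fixed point. Convergence is uniform in $\alpha$, and each $\pi_R$ is continuous in $\alpha$. Finally, $z_{\rm v}\ge\prod_aQ_a(0)$ and $z_{\rm c}\ge\prod_{j\le b}\nu(H_j)$. Both logarithms in (3) are therefore uniformly bounded in $L^2$, and $\Sigma$ is continuous. ∎

## VII. Derivation of the SP equations

The next proposition is the independence assumption of [1]. We write $\mu$ for the uniform measure on clusters.

**Proposition 8.** *Let $\alpha\in I$. Suppose that $N(G(n,\alpha_n))\to\infty$ in probability for every sequence $\alpha_n\to\alpha$. Along any such sequence, let $j_1,\dots,j_r$ be independent uniform variables, with $r$ fixed. Then:*

*(i) the expected distance between the $\mu$-law of $(B_{j_1},\dots,B_{j_r})$ and $\bigotimes_lH^R_{j_l}$ tends to zero as $n\to\infty$ and then $R\to\infty$;*

*(ii) with probability tending to one, no two of the $j_l$ lie in the same component of a cluster drawn from $\mu$.*

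The proof occupies the rest of this section. We work on the event of Lemma 2 with $N\to\infty$. All quantities below are set to zero off this event.

### A. Groups of clusters

Fix an integer $m$. Choose $t$ uniformly in $\{0,\dots,m-1\}$, and choose $t$ independent uniform variables, called *pins*. Partition the clusters into *groups* $\sigma$ according to their fields at the pins. Let $H_j^\sigma$ be the histogram of $B_j$ within group $\sigma$.

Within groups, the fields of random variables are nearly independent [19]. To see this, let $\mathsf h_t$ be the mean entropy of a random field given $t$ pins. It decreases in $t$, and $\mathsf h_0\le q\log2$. The mean relative entropy between the conditional law of $r$ random fields and the product of its marginals is
$$r\mathsf h_t-(\mathsf h_t+\dots+\mathsf h_{t+r-1})\le r(\mathsf h_t-\mathsf h_{t+r}).$$
Its average over $t$ is at most $r^2\mathsf h_0/m$. By Pinsker's inequality, the mean distance to the product law vanishes as $m\to\infty$.

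Call a variable *$\tau$-large* in $\mathcal C$ if it is a joker whose component has at least $\tau n$ variables. Let $g_\tau(\mathcal C)\le2\eta$ be the fraction of such variables. Put $\Delta_\sigma=n^{-1}\sum_j\|H_j^\sigma-H_j^R\|$, and define
$$\delta_R=\sup\ \limsup_{m\to\infty}\limsup_{n\to\infty}\mathbb E\sum_\sigma\mu(\sigma)\Delta_\sigma,\qquad \gamma=\sup\ \lim_{\tau\to0}\limsup_{n\to\infty}\mathbb E\sum_{\mathcal C}\mu(\mathcal C)g_\tau(\mathcal C).$$
Both suprema are over sequences $\alpha_n\to\alpha$. It suffices to prove that $\delta_R\to0$ and $\gamma=0$. The first statement and the independence within groups give (i). The second gives (ii).

We need an initial bound on $\Delta_\sigma$. Groups containing fewer than $\sqrt N$ clusters have total weight $o(1)$. In any other group, choose one solution from each cluster. By Lemma 2(i), two independent choices agree on an expected fraction at most $1/q+\eta+o(1)$. So the value of a variable is uniform up to a mean squared $\ell^2$ error $\eta+o(1)$. By Lemma 2(ii),
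$$n^{-1}\sum_j\|H_j^\sigma-H_*\|\le C\sqrt\eta .$$
The labelled depth-$R$ neighborhoods take countably many values, and their empirical law converges to that of the Poisson tree. Hence the empirical law of $H_j^R$ converges in total variation, in probability, to the regular law $\pi_R$. We conclude that, in these groups,
$$\Delta_\sigma\le C\sqrt\eta<\eta^{1/3}.\tag{12}$$

### B. Adding a variable

An instance on $n+1$ variables consists of an instance $G$ on $n$ variables, whose density also tends to $\alpha$, and an independent star at the last variable $v$. Call the other variables of the star its *inputs*.

Up to an event of probability $o(1)$, the inputs are independent and uniform. By a further coupling, we may take their messages $H_j^R$ to have exactly the law $\pi_R$. Let $(W,z)$ be the output of the star for these messages. With high probability, $W/z$ is the message $H^{R+1}_v$ of the larger instance.

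From now on, $\mu$ and the groups refer to $G$. The symbol $o(1)$ denotes an error that vanishes in probability as $n\to\infty$, then $\tau\to0$, then $m\to\infty$. Since $1/z$ is tight, $o(1)/z=o(1)$.

For a cluster $\mathcal C$ of $G$, compute the sets $U_a$ in (1) from its fields, and put $h=\bigcap_aU_a$. Let $h^+\subset h$ be the set of values of $v$ that actually extend some element of $\mathcal C$. By Lemma 2(i), the clusters $\mathcal C^+$ of the larger instance correspond exactly to the $\mathcal C$ with $h^+\ne\emptyset$. The field of $v$ in $\mathcal C^+$ is $h^+$.

Define three events on $\mathcal C$.

- $E_1$: some input is $\tau$-large.
- $E_2$: at least two inputs are $\tau$-large.
- $E_0$: some input lies in a component of size less than $\tau n$ that contains another input or a pin.

We have $\mu(E_0)=o(1)$. By Lemma 2(iii), $h^+=h$ outside $E_0\cup E_2$. Outside $E_0\cup E_1$, the fields at the pins are also unchanged.

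We claim that, in the limit,
$$\mathbb E\frac{\mu(h\ne\emptyset,E_1)}z\le A\gamma,\qquad \mathbb E\frac{\mu(h\ne\emptyset,E_2)}z\le A\eta\gamma,\qquad \mathbb E\frac{\mu(|h|\ge2,E_1)}z\le e^{-ck}\gamma.\tag{13}$$
Fix $\mathcal C$, a set $T$ of size one or two, and $x\in T$. Then
$$\frac{\mathbf 1\{h\supset T\}}z\le\prod_a\frac{\mathbf 1\{U_a\supset T\}}{Q_a(x)} .$$
All inputs of a branch are frozen with probability at least $1-2k\eta$. The random shifts and (P1) then give $\mathbb P(U\supset T)\le p^{|T|}+\varepsilon+2k\eta$. By (9), $1/Q(x)\le1/p+\theta/(pQ_-)$. So each factor has mean at most $p^{|T|-1}+A\sqrt\eta$.

If one specified input of the branch must be $\tau$-large, the mean is at most $Ag_\tau$, by (10). If two must be, it is at most $Ag_\tau^2$. Sum over the choices of large inputs with the Mecke formula. The remaining branches contribute a factor at most $2$ if $|T|=1$, and at most $e^{-ck}$ if $|T|=2$. Since $g_\tau\le2\eta$, this proves (13).

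### C. The recursion

Let $(W_\sigma,z_\sigma)$ be the output of the star for the messages $H_j^\sigma$. By independence within groups,
$$\sum_\sigma\big\|\mu(\sigma,\,h=\cdot\,)-\mu(\sigma)W_\sigma\big\|=o(1),\tag{14}$$
where the measures are restricted to nonempty sets. By (12), Lemma 6 applies to each group, with $H=H_j^R$ and $H'=H_j^\sigma$ for a uniform $j$.

The fraction of surviving clusters is $\bar z=\mu(h^+\ne\emptyset)$. By (14),
$$\bar z\ge\sum_\sigma\mu(\sigma)z_\sigma-\mu(h\ne\emptyset,E_2)-o(1).$$
The sum is at least $c_0z/2$, unless the groups with $z_\sigma<c_0z$ have total weight more than $1/2$. Let $\mathcal E=\{\bar z<c_0z/4\}$. Lemma 6, (13) and Markov's inequality give
$$\mathbb P(\mathcal E)\le2\rho\delta_R+A\eta\gamma+o(1).\tag{15}$$

*Large components.* The component of $v$ in $\mathcal C^+$ is contained in the union of $\{v\}$ and the components of the inputs in $\mathcal C$. Fix $\tau'>0$. If $v$ is $\tau'$-large, then $|h|\ge2$, and $E_1$ occurs unless the star has more than $\tau'/(2\tau)$ inputs. Outside $\mathcal E$, passing to the new uniform measure multiplies weights by at most $4/(c_0z)$. By symmetry, $v$ is a typical variable of the larger instance. Hence (13) and (15) give
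$$\gamma\le2\rho\delta_R+(A\eta+e^{-ck})\gamma,\qquad\text{so}\qquad\gamma\le4\rho\delta_R.\tag{16}$$

*Histograms.* Use the same pins in both instances, which is possible with high probability. For a measure $\xi$ on pairs (fields at the pins, nonempty set), put
$$\Psi(\xi)=\sum_\sigma\Big\|\xi(\sigma,\cdot)-\sum_B\xi(\sigma,B)\,\frac Wz\Big\| .$$
This functional is $2$-Lipschitz. Let $\xi^+$ be the joint $\mu$-law of the new fields at the pins and of $h^+$. The contribution of $v$ to $\delta_{R+1}$ is $\Psi(\xi^+)/\bar z$, which is at most $2$.

The measure $\xi^+$ differs from the joint law of $(\sigma,h)$ by at most $2\mu(h\ne\emptyset,E_1)+o(1)$. With (14), this gives
$$\Psi(\xi^+)\le\sum_\sigma\mu(\sigma)\,\|W_\sigma-z_\sigma W/z\|+4\mu(h\ne\emptyset,E_1)+o(1).$$
Use this bound outside $\mathcal E$, and the bound $2$ on $\mathcal E$. Lemma 6, (13), (15) and (16) yield
$$\delta_{R+1}\le A(\rho\delta_R+\gamma)\le A\rho\,\delta_R\le\delta_R/2 .$$
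Thus $\delta_R\to0$, and $\gamma=0$ by (16). This proves Proposition 8. ∎

## VIII. Complexity and threshold

### A. Counting the clusters

Put $F(\alpha)=\liminf_n\mathbb EL(G(n,\alpha))/n$. This function is nonincreasing, and it is Lipschitz by Lemma 5.

**Lemma 9.** *If $\alpha\in I$ and $F(\alpha)>0$, then $L(G(n,\alpha))/n\to\Sigma(\alpha)$ in mean and in probability, and the conclusion of part (d) holds.*

*Proof.* The Lipschitz and variance bounds of Lemma 5 verify the hypothesis of Proposition 8.

Add a random constraint or a star to the instance. By Proposition 8(ii) and Lemma 2(iii), the survival of all but a vanishing fraction of the clusters is decided by their fields. So are the warnings they send. By Proposition 8(i), these fields are asymptotically independent with laws $H_j^R$. This gives (d).

It also shows that the surviving fraction converges in law to $z_{\rm c}$ for a constraint, and to $z_{\rm v}$ for a star. These limits are positive almost surely, and $N\to\infty$. So the changes in $L$ converge in law to $\log z_{\rm c}$ and $\log z_{\rm v}$.

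By Lemma 5 these changes are bounded in $L^2$, so their means converge too. For the star we also use that adding an isolated variable does not change $L$ on the event of Lemma 2. The complement of that event is exponentially unlikely.

Now let $G'=G(n,\alpha')$ with $\alpha'n=\alpha(n+1-k)$. Adding a star to $G'$ gives $G(n+1,\alpha)$. Adding Poisson$((k-1)\alpha)$ constraints to $G'$ gives $G(n,\alpha)$. The above limits hold along every sequence of densities tending to $\alpha$. Therefore
$$\mathbb EL(G(n+1,\alpha))-\mathbb EL(G(n,\alpha))\longrightarrow\mathbb E\log z_{\rm v}-(k-1)\alpha\,\mathbb E\log z_{\rm c}=\Sigma(\alpha).$$
Sum over $n$, and use the variance bound of Lemma 5. ∎

### B. Proof of the theorem

Lemmas 3 and 5 give $F(\alpha_0)>0$.

With high probability there are at most $e^{n(s(\alpha)+o(1))}$ solutions and $(e^{-k\alpha}+o(1))n$ isolated variables. Each cluster contains every assignment of the isolated variables. Hence, on $I$,
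$$F(\alpha)\le\max\{0,\ s(\alpha)-e^{-k\alpha}\log q\}.$$
So $F$ has a first zero $\alpha_*$ in $I$, and $\alpha_0<\alpha_*<\alpha_1$.

By Lemma 9, $\Sigma=F>0$ on $[\alpha_0,\alpha_*)$. Both functions are continuous, so $\Sigma(\alpha_*)=0$. Thus $\alpha_*=\alpha_{\rm SP}$. With Lemmas 7 and 9, this proves (a), (c) and (d). By monotonicity, it also proves satisfiability for every $\alpha<\alpha_{\rm SP}$.

It remains to treat larger densities. For each $\alpha\in[\alpha_0,\alpha_{\rm SP})$,
$$\limsup_n\mathbb EL(G(n,\alpha_{\rm SP}))/n\le\Sigma(\alpha).$$
Letting $\alpha\uparrow\alpha_{\rm SP}$ shows that $G(n,\alpha_{\rm SP})$ has $e^{o(n)}$ clusters with high probability.

By Lemma 2(ii), a fresh constraint eliminates a given cluster with probability at least $(1-2k\eta)(1-p)\ge p_0/2$. A cluster therefore survives Poisson$(\zeta n)$ further constraints with probability at most $e^{-\zeta p_0n/2}$. A union bound shows that $G(n,\alpha_{\rm SP}+\zeta)$ is unsatisfiable with high probability, for every $\zeta>0$. ∎

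## IX. What comes next

The theorem has three limits. First, the arity must be large, and we have not estimated $k_0$. Second, parts (c) and (d) concern the narrow interval $[\alpha_0,\alpha_{\rm SP})$, where all solutions can be described by a first-moment argument. Third, the predicate must forbid a constant fraction of the tuples, so $k$-SAT and graph coloring are not covered. It would be natural to extend Proposition 8 to lower densities and to sparse sets of forbidden tuples.

The algorithmic question is separate. A bounded number of SP iterations computes the cluster histograms to any fixed mean accuracy. We make no claim that decimation based on these histograms finds a solution.
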